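\documentclass[10pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\GSp}{\operatorname{GSp}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GO}{\operatorname{GO}}
\newcommand{\GSO}{\operatorname{GSO}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Eis}{\operatorname{Eis}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\simi}{\operatorname{sim}}
\newcommand{\sgn}{\operatorname{sgn}}
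\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\hZ}{\widehat Z}
\newcommand{\hA}{\widehat A}
\newcommand{\hW}{\widehat W}

\title{A Categorical Local Langlands Correspondence for $\GSp(4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E50, 11F70, 14F08}

\begin{document}

\begin{abstract}
For every $p$-adic field $F$, we lift the local Langlands correspondence of Gan and Takeda to an equivalence between the bounded derived category of finitely generated smooth representations of $\GSp_4(F)$ and an explicit category of coherent complexes on the stack of $L$-parameters.
\end{abstract}

\maketitle

\section{\bf Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$ whose residue field has $q$ elements. Write $W_F\supset I_F$ for its Weil and inertia groups, and fix $\Fr\in W_F$ with $|\Fr|=q$. Put $G=\GSp_4$ and $G^\vee=\GSp_4(\C)$. A {\em semisimple parameter} is a continuous homomorphism $\rho:W_F\to G^\vee$ with $\rho(\Fr)$ semisimple. An {\em $L$-parameter} is a pair $\phi=(\rho,N)$ with $N\in\Lie G^\vee$ and $\Ad\rho(w)N=|w|N$. We denote its centralizer by $S_\phi$ and set $A_\phi=\pi_0(S_\phi)$.

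Gan and Takeda \cite{GT} constructed a surjection
\[ L:\Pi(\GSp_4)\longrightarrow\Phi(\GSp_4) \]
from irreducible representations to conjugacy classes of $L$-parameters, whose fiber over $\phi$ is indexed by the characters of $A_\phi$. This describes the simple objects in the category of smooth representations. Hellmann \cite{He}, Zhu \cite{Z1}, Ben-Zvi--Chen--Helm--Nadler \cite{BCHN} and Fargues--Scholze \cite{FS} predict much more: the whole derived category should embed in the category of coherent complexes on the moduli stack of parameters. In this paper we construct such an embedding for $\GSp_4$, for every $p$. We also determine its image, and we show that it contains the map $L$ together with the labelling of its fibers.

\vskip 5pt
We need some notation. All categories of complexes are dg categories, and all functors between them are derived. Let $J$ be a parabolic or Levi subgroup of $G^\vee$, with Lie algebra $\mathfrak j$. Let $\mathcal A_J$ be the smooth stack of pairs $(\rho,N)$ modulo $J$, where $\rho:W_F\to J$ is trivial on an open subgroup of $I_F$ (but need not be semisimple) and $N\in\mathfrak j^{\rho(I_F)}$. Let
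\[ j:X_J\longrightarrow\mathcal A_J \]
be the derived zero locus of $\Ad\rho(\Fr)N-qN\in\mathfrak j^{\rho(I_F)}$. We write $X_M$ for $X_{M^\vee}$, $X_P$ for $X_{P^\vee}$ and $X$ for $X_G$. For a Levi subgroup $M$, the stack $X_M$ is the usual stack of Langlands parameters \cite{DHKM,He,Z1}. Let $\Coh(X_M)$ be the category of bounded coherent complexes supported on finitely many connected components. A standard parabolic subgroup $P$ with Levi factor $M$ gives a functor $\Eis_P$, by pulling back and pushing forward along $X_M\leftarrow X_P\to X_G$.

We call $\cF\in\Coh(X_M)$ {\bf small} if the following holds for each semisimple parameter $\rho$ of $M$: the weights of a maximal torus of $S_\rho$ on the derived fiber of $j_*\cF$ at $(\rho,0)$ lie in the convex hull of its weights on
\[ {\bigwedge}^{\bullet}\big((\Lie M^\vee)^{\rho(I_F)}\big)^*. \]
The latter are the weights that occur for $\cF=\cO$. Small complexes form a thick subcategory $\Coh^{sm}(X_M)$.

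On the other side, let $D(M)$ be the bounded derived category of finitely generated smooth complex representations of $M(F)$. Let $W_M$ be the compactly induced Gelfand--Graev representation. Let $i_{\bar P}$ denote normalized induction from the parabolic subgroup opposite to $P$.

\vskip 8pt
\noindent{\bf \underline{Main Theorem}}
\vskip 5pt

\noindent There are {\em equivalences} of categories
\[ \LL_M:D(M)\longrightarrow\Coh^{sm}(X_M), \]
one for each standard Levi subgroup $M$ of $\GSp_4$, with the following properties. We write $\LL=\LL_G$.
\vskip 5pt

\noindent (i) $\LL_M$ is $\cO(X_M)$-linear. Here $f\in\cO(X_M)$ acts through the element of the Bernstein center whose value on an irreducible representation is the value of $f$ on its $L$-parameter.
\vskip 5pt

\noindent (ii) $\LL_M$ sends each nonzero Bernstein component of $W_M$ to the structure sheaf of the corresponding connected component of $X_M$.
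\vskip 5pt

\noindent (iii) One has $\LL\circ i_{\bar P}\cong\Eis_P\circ\,\LL_M$. The same holds with $G$ replaced by a standard Levi subgroup containing $M$.
\vskip 5pt

\noindent (iv) Let $\pi\in\Pi(\GSp_4)$ and $\phi=L(\pi)=(\rho,N)$. Let $P_\pi$ be the projective cover of $\pi$, formed after completing $\cO(X)$ at $\rho$. The $L$-parameters $(\rho,N')$ in the support of $\LL(P_\pi)$ are exactly those in the closure of the conjugacy class of $\phi$. Near $\phi$, the complex $\LL(P_\pi)$ is a sheaf. Its fiber at $\phi$ is a line, on which $S_\phi$ acts by the character of $A_\phi$ indexing $\pi$.
\vskip 5pt

\noindent (v) If $\pi$ is an essentially discrete series representation, then $\LL(\pi)$ is a line bundle on the closure of $L(\pi)$ in $X$.
\vskip 5pt

\noindent (vi) Properties (i)--(iv) determine each $\LL_M$ up to isomorphism.
\hfill$\blacksquare$
\vskip 8pt

By (iv), both $L$ and the internal parametrization of the $L$-packets can be read off from $\LL$. The functor also computes all Ext groups between finitely generated representations in terms of parameters. Passing to ind-completions, it embeds the derived category of all smooth representations of $\GSp_4(F)$ in $\operatorname{IndCoh}(X)$.

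The theorem of \cite{GT} is an input to our proof. Our result concerns the split group only: we do not treat the other strata of $\mathrm{Bun}_G$ in the conjecture of \cite{FS}, and we do not compare $\LL$ with the spectral action defined there.

\vskip 5pt
The correspondence of \cite{GT} was shown to satisfy the endoscopic character identities by Chan--Gan \cite{CG}, and it was extended to fields of odd characteristic by Ganapathy \cite{Ga}. On the categorical side, Hellmann \cite{He} treated the Iwahori block of $\GL_2$. The work closest to ours is \cite{BCHN}, which embeds the Iwahori block of any split group, and all blocks of $\GL_n$. Zhu \cite{Z2} proved a categorical correspondence in depth zero for unramified groups, and Dat--Fintzen \cite{DF} give a reduction to depth zero in the tame setting. For the conjecture of \cite{FS} itself, see the program of Hansen--Mann \cite{HM} and the work of Castro \cite{Ca} at generic parameters. As far as we know, an embedding covering every block of $\GSp_4(F)$ for every $p$ is new, and so is the description of its image. We use neither types nor the results just quoted, so the wild parameters at $p=2$ need no special treatment.

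\vskip 5pt
The proof has three steps. First, a weight argument shows that the morphisms from a small complex to an Eisenstein sheaf are computed by one extreme weight space of its fiber. This gives the vanishing of higher Ext groups between Eisenstein sheaves. Second, morphisms between induced representations and morphisms between Eisenstein sheaves both act faithfully on the same Whittaker spaces, and it suffices to compare them in codimension one. Third, a small complex orthogonal to all Eisenstein sheaves has no extreme weights, and we show that such complexes come exactly from the non-generic supercuspidal representations.

Several of these ideas have a history. Weight arguments of this kind go back to Teleman \cite{Te}. Smallness is modelled on the window categories of \v Spenko--Van den Bergh \cite{SV} and Halpern-Leistner--Sam \cite{HLS}, versions of which P\u adurariu--Toda \cite{PT} use in the geometric Langlands program. The second step is in the spirit of the description of Hecke algebras by Ginzburg--Kapranov--Vasserot \cite{GKV}. The orbit argument behind (iv) is familiar from Kazhdan--Lusztig \cite{KL}.

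Section \ref{S:reps} collects what we need from representation theory, and Section \ref{S:stack} describes $X$ locally. Sections \ref{S:small} and \ref{S:discrete} study the sheaves that generate $\Coh^{sm}(X)$. The equivalence is constructed in Section \ref{S:construct}. We recover the $L$-packets in Section \ref{S:packets} and prove uniqueness in Section \ref{S:char}. We write the arguments for $G$. They apply without change to its proper Levi subgroups, which are isomorphic to $\GL_2\times\GL_1$ or $\GL_1^3$.

\section{\bf Representations of $\GSp_4$}\label{S:reps}

We use the following results of Bernstein \cite{Be}. The category of smooth representations is a product of blocks, is locally noetherian, and has finite global dimension. Each block is the module category of an algebra which is finite over its center. Parabolic induction and Jacquet functors preserve finitely generated projective objects. In particular, $D(M)$ is the category of bounded complexes of finitely generated projectives.

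Call a block {\em generic} if it contains a generic representation. All Levi subgroups of $G$ have connected center, so the Whittaker datum is unique up to conjugacy. Each generic cuspidal support carries exactly one generic irreducible representation $\pi$, and $\dim\Hom(W_M,\pi)=1$. In the next result, projectivity is proved in the appendix of \cite{CS}, and the rest is in \cite[\S\S2, 4]{BH}.

\begin{Prop}\label{P:GG}
(i) $W_M$ is projective. Its component in a generic block is finitely generated, and its endomorphism ring is the center of that block. Its other components vanish.

\noindent (ii) There is a natural isomorphism $\Hom_G(W_G,i_{\bar P}\tau)\cong\Hom_M(W_M,\tau)$.
\end{Prop}

The properties of $L$ that we use are listed below. They are contained in the Main Theorem, Thm.~5.6, Lemma~6.2 and \S7 of \cite{GT}, together with the list of parameters of non-supercuspidal representations in \cite[Prop.~13.1]{GT2} or \cite[\S A.5]{RS}.

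\begin{Prop}\label{P:L}
The map $L$ commutes with twisting, and its fiber over $\phi$ has $\#A_\phi\le2$ elements. It sends essentially tempered (resp.\ discrete series) representations to essentially tempered (resp.\ discrete) parameters. When the fiber has two elements, the trivial character indexes the generic one. Moreover:

\noindent (i) Generic supercuspidal representations correspond bijectively to discrete parameters with $N=0$. If $\pi$ lies in a generic block and $L(\pi)=(\rho,N)$, then $\rho$ is the parameter of the cuspidal support of $\pi$.

\noindent (ii) $A_\phi\ne1$ if and only if $\phi=\phi_1\oplus\phi_2$, with $\phi_i$ discrete parameters of $\GL_2$ of determinant $\simi\phi$. If $\phi_1\not\cong\phi_2$, the non-generic member of the packet is supercuspidal, and every non-generic discrete series representation arises in this way. If $\phi_1\cong\phi_2$, the packet consists of the two summands of a representation induced from a discrete series representation of the Klingen Levi subgroup. All other essentially tempered representations are generic.

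\noindent (iii) The parameter of a Langlands quotient is that of its inducing representation.
\end{Prop}

A {\em cuspidal datum} $\sigma$ will mean a standard parabolic subgroup $Q_\sigma$, with Levi factor $M_\sigma$, together with an inertial class of generic supercuspidal representations of $M_\sigma(F)$. We allow $Q_\sigma=G$. Let $A_\sigma$ be the ring of functions on this class, and let $W_\sigma$ be the corresponding component of $W_{M_\sigma}$. Then $W_\sigma$ is a progenerator of its block, with endomorphism ring $A_\sigma$. Put
\[ \Pi_\sigma=i_{\bar Q_\sigma}W_\sigma. \]
These are finitely generated projectives, and they generate the generic blocks.

\begin{Lem}\label{L:aut}
One has $\Hom(W_G,\Pi_\sigma)=A_\sigma$. The $A_{\sigma'}$-module $\Hom(\Pi_\sigma,\Pi_{\sigma'})$ is finitely generated and projective.
\end{Lem}

\begin{proof}
The first claim is Prop.~\ref{P:GG}(ii). The component of the Jacquet module of $\Pi_\sigma$ along $\bar Q_{\sigma'}$ in the block of $W_{\sigma'}$ corresponds to a finitely generated projective $A_{\sigma'}$-module. By Frobenius reciprocity, $\Hom(\Pi_\sigma,\Pi_{\sigma'})$ is its dual.
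\end{proof}

Every other block of $G$ is that of a non-generic supercuspidal representation $\pi$. Its center is $Z_\pi=\cO(\C^\times/\Gamma_\pi)$, where $\Gamma_\pi$ is the finite group of unramified twists fixing $\pi$. The quotient of $G(F)$ by the subgroup generated by compact elements is cyclic, so the restriction of $\pi$ to that subgroup is multiplicity free. Hence this block is the category of $Z_\pi$-modules.

Finally we recall the rank one theory \cite[\S5.4]{Si1}, \cite{Si2}. Let $\tau$ be a supercuspidal representation of a maximal Levi subgroup, not fixed by a non-trivial element of the relative Weyl group. The two standard intertwining operators between opposite parabolic subgroups are regular at $\tau$, and their composite is the inverse $\mu^{-1}$ of the Plancherel measure. If the induced representation is irreducible, then $\mu^{-1}(\tau)\neq0$. Otherwise $\mu^{-1}$ has a simple zero at $\tau$, and the induced representation has length two. Its discrete series constituent is then the quotient when the exponent of $\tau$ is negative for the inducing parabolic subgroup.

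\section{\bf The Stack of Langlands Parameters}\label{S:stack}

Homomorphisms from a finite group to $J$ are rigid up to conjugacy. Therefore
\[ \mathcal A_J=\coprod_\tau\,(J_\tau^+\times\Lie J_\tau)/J_\tau, \]
where $\tau$ runs over the restrictions to $I_F$, $J_\tau$ is the centralizer of $\tau$, and $J_\tau^+$ is the coset of $J_\tau$ formed by the possible images of $\Fr$. From this description, $X_P\to X_G$ is proper and $X_P\to X_M$ has finite Tor dimension. So $\Eis_P$ preserves coherence. It is transitive by base change.

Fix a semisimple parameter $\rho$. We shall always use the notation
\[ S=S_\rho,\qquad V=\{N\in\Lie G^\vee:\Ad\rho(w)N=|w|N\}, \]
and $T$ will be a maximal torus of $S$. The hyperbolic part of $\rho(\Fr)$ gives a real cocharacter of $T$ which is positive on all weights of $V$. Hence some cocharacter of $T$ contracts $V$.

For $u\in S$, let $\rho_u$ agree with $\rho$ on $I_F$ and send $\Fr$ to $u\rho(\Fr)$. Suppose that $\rho$ takes values in $M^\vee$, and let $J$ be $M^\vee$, $P^\vee$ or $G^\vee$. Put $S_J=S\cap J$ and $V_J=V\cap\Lie J$. Let $R_J$ be the base change of $\cO(S_J^\circ)$ to the completion of $\cO(S_J^\circ)^{S_J}$ at the identity. Let
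\[ Y_J\subset\Spec R_J\times V_J \]
be the derived zero locus of $uN-N\in V_J$. We drop the subscript when $J=G^\vee$.

\begin{Lem}\label{L:local}
The map $(u,N)\mapsto(\rho_u,N)$ identifies $Y/S$ with the base change of $X$ to the completion $\hZ$ of $\cO(X)$ at $\rho$, and $\hZ=R^S$. For $J=M^\vee$ or $P^\vee$, it identifies $Y_J/S_J$ with the base change of $X_J$ to the completion of $\cO(X_M)$ at $\rho$.
\end{Lem}

\begin{proof}
Put $s=\rho(\Fr)$ and $\tau=\rho|_{I_F}$. Suppose first that $J$ is reductive. The closed orbits in $J_\tau^+$ are the semisimple ones, and $S_J^\circ s$ is transversal to the orbit of $s$. By Luna's slice theorem \cite{Lu}, the stack $J_\tau^+/J_\tau$ becomes $\Spec R_J/S_J$ after completing its ring of functions at $s$.

If $J=P^\vee$, with unipotent radical $U$, apply this to $M^\vee$. For $u\in\Spec R_{M^\vee}$, the operator $1-\Ad(us)$ is invertible on $\Lie U_\tau/\Lie S_U$, where $S_U=S\cap U$. Indeed its determinant is an invariant function which is nonzero at $u=1$. By induction along the central series, conjugation gives an isomorphism
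\[ U_\tau\times^{S_U}(S_U\,us)\longrightarrow U_\tau\,us. \]
So the same conclusion holds for $J=P^\vee$.

Now decompose $\Lie J_\tau$ into eigenspaces for $\Ad s$. The $q$-eigenspace is $V_J$. On each of the others $\Ad(us)-q$ is invertible, for the same reason as before, so these coordinates cancel against their equations. This leaves $Y_J$. Since $V$ is contracted, the invariant functions on $Y_J$ do not involve $N$. Thus the rings that we completed are those in the statement.
\end{proof}

\begin{Cor}\label{C:center}
Passage to parameters identifies the centers of the generic blocks with the rings of functions on the connected components of $X$.
\end{Cor}

\begin{proof}
The centralizer of $T$ is a minimal Levi subgroup containing the image of $\rho$. So by Prop.~\ref{P:L}(i) and the correspondence for $\GL_1$ and $\GL_2$, generic cuspidal supports are in bijection with semisimple parameters. This bijection is a morphism, because it respects twisting. The stabilizer of a cuspidal support in the relative Weyl group is the Weyl group of $T$ in $S$. By Chevalley's restriction theorem, both completed local rings are the invariants of this group in
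\[ \hA:=\text{the completion of $\cO(T)$ at $1$}. \]
Hence the morphism is \'etale and bijective.
\end{proof}

Let $\Delta\subset X^*(T)\otimes\mathbb R$ be the convex hull of the weights of $\bigwedge^\bullet V^*$. It is the Minkowski sum of the segments $[-\beta,0]$, for $\beta$ a weight of $V$. Call $\rho$ {\em special} if some $(\rho,N)$ is the parameter of a non-generic supercuspidal representation.

\begin{Lem}\label{L:list}
(i) $S$ is connected unless $\rho=\xi_1\oplus\xi_2$, with $\xi_i$ irreducible of dimension $2$ and determinant $\simi\rho$. In that case $V=0$, and $S=\C^\times\times\mu_2$ or $\GO_2(\C)$ according as $\xi_1\not\cong\xi_2$ or $\xi_1\cong\xi_2$.

\noindent (ii) If $V\ne0$, then $S$ has semisimple rank at most $1$. For $\rho$ outside a closed set of codimension $2$, either $V=0$, or $S$ is a torus and $V$ is a line.

\noindent (iii) Every character of $T$ lying in $\Delta$ is a vertex, with two exceptions.
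\begin{itemize}
\item[(a)] $\rho$ is special and $V\neq0$. Then $S=T$, and the only other character is the center $\epsilon$ of $\Delta$.
\item[(b)] The derived group of $S$ is $\SL_2$, and $V$ is its adjoint representation. Then the other characters are trivial on $T\cap\SL_2$.
\end{itemize}
\end{Lem}

\begin{proof}
If $\rho$ is discrete, then $V=0$ and $S$ is $\C^\times$ or $\C^\times\times\mu_2$. Otherwise there are three cases. In the first two, $\xi$ is irreducible of dimension $2$.

Suppose that $\rho=\chi\oplus\xi\oplus\chi^{-1}\det\xi$. If $\chi^2=\det\xi$, then $S\cong\SL_2\times\C^\times$ and $V=0$. If not, $S$ is the torus of elements $(a,z,z^2/a)$. Then $V\ne0$ only if $\chi^2=|\cdot|^{\pm1}\det\xi$, which means that $\rho$ is special. In that case $V$ is a line of weight $(a/z)^{\pm2}$, and we are in (a).

Suppose that $\rho=\xi\oplus\xi\chi$ with $\simi\rho=\chi\det\xi$. If $\xi\chi\cong\xi$, then $V=0$, and $S$ is $\GO_2$ or $\GL_2$ according as $\chi=1$ or not. Otherwise $S$ is the torus of pairs $(a,b)$. Then $V$ is the $|\cdot|$-eigenspace of $\Ad^0\xi\otimes(\chi\oplus\chi^{-1})$. It is zero or a line of weight $(a/b)^{\pm1}$, which is a primitive character.

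Suppose that $\rho$ is a sum of characters. Then $S\cap\Sp_4$ is a product of general linear and symplectic groups, so $S$ is connected. Here $T$ is a maximal torus of $G^\vee$. The weights of $V$ are roots lying on an affine line which misses $0$, and if $V\ne0$ the roots of $S$ are parallel to that line. If $V\neq0$ and either $\dim V>1$ or $S\ne T$, then two independent roots take prescribed values on $\rho$. This proves (ii).

The characters in the real span of the roots form the root lattice, since $G^\vee$ has connected center. Each root is primitive, and two independent roots form a basis unless both are long. If the weights of $V$ are exactly two long roots, then $S=T$ and
\[ \rho=(\chi\oplus\chi\eta)\otimes(|\cdot|^{1/2}\oplus|\cdot|^{-1/2}),\qquad\eta^2=1\ne\eta. \]
This $\rho$ is special, and we are in (a). The only remaining possibility is that the weights are $\gamma-\alpha,\gamma,\gamma+\alpha$, with $\alpha$ and $\gamma$ short and $\alpha$ a root of $S$. Then $\Delta$ is a hexagon, whose lattice points are its vertices, $-\gamma$ and $-2\gamma$. This is (b).
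\end{proof}

For a proper Levi subgroup in place of $G$, the group $S$ is connected and neither exception occurs.

\section{\bf Small Complexes and Eisenstein Sheaves}\label{S:small}

Ext groups between coherent complexes on a component of $X$ are finitely generated over its ring of functions, and they commute with base change to $\hZ$. So we may compute them on the stacks $Y/S$.

Put $D=R\otimes\Sym V^*$, and let $o=(1,0)\in\Spec D$. An object $\cF$ of $\Coh(Y/S)$ is an equivariant dg module over the Koszul algebra $K=D\otimes\bigwedge^\bullet V^*$. Set
\[ \fib(\cF)=H^\bullet(\cF\otimes_D\C_o). \]
This is a finite-dimensional graded representation of $S$. Every non-empty closed $S$-stable subset of $\Spec D$ contains $o$, so Nakayama's lemma holds for equivariant modules. As $S$ is reductive, $\cF$ has a {\em minimal model} over $D$: a complex $D\otimes\fib(\cF)$ whose differential vanishes at $o$.

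Write $(\Lie G^\vee)^{\rho(I_F)}=V\oplus V'$. The fiber in the definition of smallness is $\fib(\cF)\otimes\bigwedge^\bullet V'^*$. Minkowski addition of polytopes can be cancelled in inclusions. Hence {\em $\cF$ is small if and only if, for each $\rho$, the weights of $\fib(\cF)$ lie in $\Delta$}.

\vskip 5pt
For a cuspidal datum $\sigma$, let $\cO_\sigma$ be the structure sheaf of the corresponding component of $X_{M_\sigma}$, and put
\[ \cE_\sigma=\Eis_{Q_\sigma}\cO_\sigma. \]
The ring $A_\sigma$ acts on $\cE_\sigma$. After completion at $\rho$, the sheaf $\cE_\sigma$ is a direct sum of objects $\cE_t$, indexed by the points $t\in\Spec A_\sigma$ over $\rho$. If $\rho$ is discrete, then $Y=\Spec\hZ$ and $\cE_t=\cO$.

Assume that $\rho$ is not discrete. Let $\lambda$ be a {\em generic} cocharacter of $T$, meaning one which kills no nonzero weight of $T$ in $\Lie G^\vee$. It defines a parabolic subgroup of $G^\vee$, whose Levi factor is a product of general linear groups in which $\rho$ is discrete. This parabolic subgroup meets $S$ in a Borel subgroup $B$ of $S^\circ$. Its Lie algebra meets $V$ in the sum $V_B$ of the weight spaces on which $\lambda$ is positive. We get a map
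\[ f:Y_B/B\longrightarrow Y/S,\qquad\text{and we put }\ \cE_\lambda=f_*\cO. \]
By Lemma \ref{L:local}, the objects $\cE_t$ are exactly the objects $\cE_\lambda$. Let $v_\lambda$ be the weight of $\det V_B^*$, and let $d_\lambda=\dim V_B$. Then $v_\lambda$ is the unique point of $\Delta$ at which $\lambda$ is minimal. Every vertex of $\Delta$ is of this form.

\begin{Prop}\label{P:key}
Suppose that the weights of $\fib(\cF)$ lie in $\Delta$. Then $\RHom(\cF,\cE_\lambda)$ is a perfect complex of $\hA$-modules, and
\[ \RHom(\cF,\cE_\lambda)\otimes_{\hA}\C\;\cong\;\big(\fib(\cF)_{v_\lambda}\big)^*[d_\lambda]. \]
\end{Prop}

\begin{proof}
Write $v=v_\lambda$ and $d=d_\lambda$. Let $D_B=R_B\otimes\Sym V_B^*$, and let $K_B=D_B\otimes\bigwedge^\bullet V_B^*$ be the Koszul algebra of $Y_B$. We have $K_B\cong\Hom_{D_B}(K_B,D_B\otimes v)[d]$. So adjunction gives
\[ \RHom(\cF,\cE_\lambda)=\RHom_{K_B,B}(f^*\cF,K_B)=\RHom_{D_B,B}(f^*\cF,D_B\otimes v)[d]. \]

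Put $\cF_B=\cF\otimes_DD_B$. On $B\times V_B$ the section $uN-N$ takes values in $V_B$. Hence $K\otimes_DD_B$ contains $\Lambda=\bigwedge^\bullet(V/V_B)^*$ as a subalgebra with zero differential, and $K_B=(K\otimes_DD_B)\otimes_\Lambda\C$. Thus $f^*\cF=\cF_B\otimes_\Lambda\C$. The Koszul resolution of $\C$ over $\Lambda$ gives this complex of $B$-equivariant $D_B$-modules an exhaustive increasing filtration, with graded pieces
\[ \cF_B\otimes\Sym^k(V/V_B)^*[2k],\qquad k\ge0. \]
By the minimal model, $\cF_B$ is a finite extension of shifts of modules $D_B\otimes\chi$ with $\chi\in\Delta$.

Let $\mathfrak u$ be the nilradical of $\Lie B$. For any character $\chi$, the complex $\RHom_{D_B,B}(D_B\otimes\chi,D_B\otimes v)$ is computed by the $T$-invariants in the Chevalley--Eilenberg complex
\[ {\bigwedge}^\bullet\mathfrak u^*\otimes D_B\otimes(v-\chi). \]
The $\lambda$-weights of $\bigwedge^\bullet\mathfrak u^*\otimes D_B$ are $\le0$, and its weight zero part is $\hA$. So the result is $0$ if $\langle\lambda,\chi\rangle>\langle\lambda,v\rangle$, and it is $\hA$ if $\chi=v$. Every $\chi\in\Delta$ falls in one of these two cases.

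The $\lambda$-weights of $(V/V_B)^*$ are positive, so the pieces with $k>0$ contribute nothing. For $k=0$, the computation shows that restriction to $\Spec\hA/T$ is an isomorphism. We obtain
\[ \RHom(\cF,\cE_\lambda)\cong\RHom_{\hA}\big((\cF\otimes_D\hA)_v,\hA\big)[d], \]
and the proposition follows.
\end{proof}

The same weight computation shows that the natural map
\begin{equation}\label{E:sections}
\hA\longrightarrow R\Gamma(Y_B/B,\cO)=\RHom(\cO,\cE_\lambda)
\end{equation}
is an isomorphism.

\begin{Prop}\label{P:eis}
Let $\lambda$ and $\lambda'$ be generic. The weights of $\fib(\cE_\lambda)$ lie in $\Delta$, and the weight $v_{\lambda'}$ occurs only in degree $-d_{\lambda'}$. If $V=0$, then $\cE_\lambda\cong\cO\otimes H^\bullet(S/B,\C)$, placed in degree $0$.
\end{Prop}

\begin{proof}
Consider the smooth subvariety $S\times^B(B\times V_B)$ of $S/B\times S^\circ\times V$. As a complex of $D$-modules, $\cE_\lambda$ is the direct image of a Koszul complex $\bigwedge^\bullet V_B^*$ on this subvariety, base changed to $R$. The subvariety contains $S/B\times\{o\}$, and its normal bundle there is the sum of the tangent bundle of $S/B$ and the bundle attached to $V/V_B$.

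By base change, every weight occurring in a given degree of $\fib(\cE_\lambda)$ therefore occurs in the same degree of some $C(\chi)[b]$. Here $-\chi$ is a sum of $b$ weights of $V$ taken without repetition, and
\[ C(\chi)=\bigoplus_aR\Gamma(S/B,\Omega^a\otimes\cO(\chi))[a]. \]

If $V=0$, only $C(0)$ occurs. It is the Hodge cohomology of $S/B$, it lies in degree $0$, and $S^\circ$ acts trivially on it. The minimal model gives the last claim, and the others follow.

If $V\ne0$, then $S/B$ is a point or $\mathbb P^1$, by Lemma \ref{L:list}. In the first case $C(\chi)=\chi$. In the second, let $n$ be the degree of $\cO(\chi)$ and let $w$ be the reflection. Then
\[ C(\chi)=R\Gamma(\cO(n))\oplus R\Gamma(\cO(n-2))[1]. \]
Its weights lie on the segment $[\chi,w\chi]\subset\Delta$. The endpoints occur only in $H^0(\cO(n))$, when $n\ge0$, and in $H^1(\cO(n-2))$, when $n\le0$. Both lie in degree $0$ of $C(\chi)$.

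A vertex $v_{\lambda'}$ lying on this segment must be an endpoint. A vertex has only one expression as minus a sum of weights of $V$, and $w$ permutes these weights. Hence $b=d_{\lambda'}$.
\end{proof}

\begin{Cor}\label{C:eis}
(i) Each $\cE_\sigma$ is small, and $\RHom(\cO,\cE_\sigma)=A_\sigma$.

\noindent (ii) $\RHom(\cE_\sigma,\cE_{\sigma'})$ is a finitely generated projective $A_{\sigma'}$-module, placed in degree $0$.

\noindent (iii) The structure sheaf of a connected component of $X$ is a direct summand of a finite sum of objects $\cE_\sigma$.
\end{Cor}

\begin{proof}
Everything is clear on the components of discrete $\rho$. Elsewhere, (i) and (ii) follow from \eqref{E:sections} and the two propositions.

For (iii), fix $\rho$ and choose $\lambda$ with $V_B=V$. Then $f$ is the base change of $\Spec R_B/B\to\Spec R/S$. By the computation for $V=0$, the sheaf $\cO$ is a summand of $\cE_\lambda$. So the composites $\cO\to\cE_\sigma\to\cO$ generate an ideal which is contained in no maximal ideal.
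\end{proof}

\section{\bf Sheaves Attached to Discrete Parameters}\label{S:discrete}

Let $\phi=(\rho,N)$ be a discrete parameter. The $4$-dimensional representation $\rho$ is multiplicity free, so $S$ is abelian. The orbit of $N$ is open in $V$, and its stabilizer $S_\phi$ has dimension $1$. Hence the weights $\beta_1,\dots,\beta_m$ of $V$ are independent and $\dim S=m+1$. With $y_i=\beta_i(u)-1$ and $y_0=\simi(u)-1$, we get
\[ Y=\Spec\,\C[[y_0,\dots,y_m]][N_1,\dots,N_m]/(y_1N_1,\dots,y_mN_m). \]
Let $Y_0\subset Y$ be defined by $y_1=\dots=y_m=0$. We regard $V$ as the locus $y_0=0$ in $Y_0$.

\begin{Lem}\label{L:node}
On $Y/S$, one has $\RHom(\cO_{Y_0},\cO_{Y_0})=\C[[y_0]]$. If $I$ is a non-empty subset of $\{1,\dots,m\}$, then $\RHom(\cO/(N_i:i\in I),\cO_V)=0$.
\end{Lem}

\begin{proof}
Over $\C[y,N]/(yN)$, the quotients by $y$ and by $N$ have periodic free resolutions, whose differentials are alternately $y$ and $N$. Apply $\Hom(-,\C[N])$ and take the part of weight zero. We get a complex $\C\to\C\to\C\to\cdots$ whose maps are alternately zero and bijective. The first map is zero for the quotient by $y$, so the cohomology is $\C$ in degree $0$. It is bijective for the quotient by $N$, so there is no cohomology. The lemma follows by taking tensor products over $i$.
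\end{proof}

Now let $\phi=L(\pi)$ with $\pi$ non-generic supercuspidal, so that $\rho$ is special. If $V\neq0$, let $\epsilon$ be the character in Lemma \ref{L:list}(iii)(a). If $V=0$, let $\epsilon$ be the non-trivial character of $\pi_0(S)$. In both cases $\epsilon|_{S_\phi}$ is the non-trivial character $\sgn$ of $A_\phi$.

The parameter $\rho$ determines $\pi$. So $\Gamma_\pi$ is also the group of scalars $z$ for which $\rho_z$ is conjugate to $\rho$. The group
\[ \widetilde S=\{(g,z)\in G^\vee\times\Gamma_\pi:g\rho g^{-1}=\rho_z\} \]
acts on $\C^\times\times V$, and $(z,N')\mapsto(\rho_z,N')$ defines a map
\[ (\C^\times\times V)/\widetilde S\longrightarrow X. \]
The map from $\C^\times/\Gamma_\pi$ to the space of semisimple parameters is finite and injective. After completion at a point of its image, the displayed map becomes $Y_0/S\to Y/S$. It is therefore a closed immersion, and $\cO(X)\to Z_\pi$ is surjective.

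The character $\epsilon$ is fixed by $\widetilde S$, and $\widetilde S/S$ is cyclic. So $\epsilon$ extends to $\widetilde S$. Let $\cC_\pi$ be the direct image in $X$ of the resulting line bundle. We choose one such sheaf for each non-generic block.

\begin{Prop}\label{P:cusp}
The sheaf $\cC_\pi$ is small, and $\RHom(\cC_\pi,\cC_\pi)=Z_\pi$. It is orthogonal, on both sides, to each $\cE_\sigma$ and to the sheaves attached to the other non-generic blocks.
\end{Prop}

\begin{proof}
Locally $\cC_\pi$ is $\cO_{Y_0}\otimes\epsilon$. Its fiber is $\epsilon$-isotypic, so it is small. Lemma \ref{L:node} gives its endomorphisms. The central subgroup $S_\phi$ of $S$ acts trivially on $Y$. It acts on $\cC_\pi$ by $\sgn$, and it acts trivially on the $\cE_t$, which are quotients of $\cO$. This gives the first orthogonality. Sheaves attached to different blocks have disjoint supports.
\end{proof}

\section{\bf Construction of $\LL$ and Exhaustion}\label{S:construct}

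\noindent{\bf \underline{Comparison of Morphisms}}
\vskip 5pt

Fix a generic block, with center $Z$, and the corresponding component of $X$. For cuspidal data $\sigma,\sigma'$ belonging to it, the functors $\Hom(W_G,-)$ and $\Hom(\cO,-)$ give maps
\begin{equation}\label{E:two}
\Hom(\Pi_\sigma,\Pi_{\sigma'})\longrightarrow\Hom_Z(A_\sigma,A_{\sigma'})\longleftarrow\Hom(\cE_\sigma,\cE_{\sigma'}).
\end{equation}
Both are compatible with composition.

\begin{Thm}\label{T:compare}
The two maps in \eqref{E:two} are injective and have the same image.
\end{Thm}

\begin{proof}
By Lemma \ref{L:aut} and Cor.~\ref{C:eis}, both outer terms are projective over $A_{\sigma'}$. Hence they are reflexive over the normal domain $Z$. It is thus enough to compare them after completion at $\rho$, for $\rho$ outside a closed set of codimension $2$.

After completion, $\Pi_\sigma$ is a sum of objects $\Pi_t$, indexed like the $\cE_t$. The indecomposable projectives of the completed block are the projective covers of its irreducible representations. The completion $\hW$ of $W_G$ is the projective cover of the generic one, and $\End\hW=\hZ$. By Lemma \ref{L:list} there are three cases.

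\vskip 5pt
\noindent{\bf Case 1: $V=0$, and $S$ is connected or $\rho$ is discrete.}
By Prop.~\ref{P:L}, the completed block has only one irreducible representation. So each $\Pi_t$ is a sum of copies of $\hW$. By Prop.~\ref{P:eis}, each $\cE_t$ is a sum of copies of $\cO$. Hence both maps are bijective. This case covers a dense open set of $\rho$, which proves injectivity in general.

\vskip 5pt
\noindent{\bf Case 2: $V=0$ and $S=\GO_2$.}
There is a single point $t$. We have $\hA=\hZ\oplus\hZ y$, where the reflection $w$ sends $y$ to $-y$. Put $\partial=y^{-1}(1-w)$, so that $\End_{\hZ}\hA=\hA\oplus\hA\partial$.

Let $E$ be the image of either map. It contains $\hA$, so $E=\hA\oplus I\partial$ for an ideal $I$. This ideal is principal because $E$ is projective over $\hA$. By Case 1 it is the unit ideal away from $y=0$. So $I=(y^n)$ for some $n$.

If $n=0$, then $E$ is a matrix algebra over $\hZ$. Suppose that $n\ge2$, and put $\mathfrak r=\mathfrak m_{\hA}\oplus I\partial$. Then $\mathfrak r^2\subset\mathfrak m_{\hZ}\End_{\hZ}\hA$ and $E=\C\oplus\mathfrak r$, so $E$ is local. In both cases $E$ has a single simple module.

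However, $\End\Pi_t$ has two simple modules, by Prop.~\ref{P:L}(ii). So does $\End\cE_t$, since $\cE_t=\cO\oplus(\cO\otimes\sgn)$. Hence $n=1$ on both sides.

\vskip 5pt
\noindent{\bf Case 3: $S$ is a torus and $V$ is a line.}
Now $\hA=\hZ$, so the morphisms between two summands form an ideal of $\hZ$. Let $\beta$ be the weight of $V$ and put $y=\beta(u)-1$, so that $Y=\Spec\hZ[N]/(yN)$.

Fix a supercuspidal representation $\tau$ of a Levi subgroup, with parameter $\rho$. Its stabilizer in the Weyl group is trivial. Up to conjugation, the points $t$ correspond to the parabolic subgroups $Q$ with this Levi factor. Call $t$ {\em positive} if $V\subset\Lie Q^\vee$, and {\em negative} otherwise.

We have $\cE_t=\cO$ for positive $t$, and $\cE_t=\cO/(N)$ for negative $t$. Consequently $\Hom(\cE_t,\cE_{t'})$ is $y\hZ$ if $t$ is negative and $t'$ is positive, and it is $\hZ$ otherwise.

On the other side, the completed block has exactly two irreducible representations, one with $N=0$ and one with $N\neq0$. Each $\Pi_t$ has endomorphism ring $\hZ$, so it is indecomposable. Consider the intertwining operators between adjacent $Q$, as recalled in Section \ref{S:reps}. Across a wall other than that of $\beta$ they are isomorphisms; such walls occur only for principal series, where this is a statement about $\GL_2$. Across the wall of $\beta$ their composite is $y$ times a unit. So the $\Pi_t$ form exactly two isomorphism classes, according to the sign of $t$.

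The representation $i_{\bar Q}\tau$ is multiplicity free, hence of length two. Take $t$ positive and adjacent to the wall of $\beta$. Along that wall the exponent of $\tau$ is negative for $\bar Q$. So the quotient of $i_{\bar Q}\tau$ is induced from the discrete series constituent in rank one, and it is generic. Thus $\Pi_t\cong\hW$ for all positive $t$.

It follows that $\Hom(\Pi_t,\Pi_{t'})=\hZ$ unless $t$ is negative and $t'$ is positive. In that case it is a proper principal ideal containing the prime element $y$. So it is $y\hZ$, and the two sides agree.
\end{proof}

\noindent{\bf \underline{Definition of $\LL$}}
\vskip 5pt

Let $\mathcal P$ be the full subcategory of $D(G)$ consisting of the $\Pi_\sigma$ and, in each non-generic block, the free module $Z_\pi$. Consider the assignment
\[ \Pi_\sigma\mapsto\cE_\sigma,\qquad Z_\pi\mapsto\cC_\pi. \]
By Cor.~\ref{C:eis} and Prop.~\ref{P:cusp}, the complexes of morphisms between these sheaves are concentrated in degree $0$. By Thm.~\ref{T:compare} and Prop.~\ref{P:cusp}, the assignment is therefore a fully faithful $\cO(X)$-linear functor on $\mathcal P$. Since $\mathcal P$ generates $D(G)$ under shifts, cones and summands, it extends uniquely to a fully faithful functor
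\[ \LL:D(G)\longrightarrow\Coh^{sm}(X). \]
Property (i) holds by construction.

By Cor.~\ref{C:eis}(iii), the structure sheaf of a component of $X$ is $\LL(W')$ for some projective $W'$ in the corresponding generic block. The construction identifies $\Hom(W',-)$ with $\Hom(W_G,-)$ as functors on the generators $\Pi_\sigma$ of that block. Both $W'$ and the component of $W_G$ are finitely generated projectives, so they are isomorphic. This is (ii).

For (iii), let $\Pi^M_\sigma$ and $\cE^M_\sigma$ be the analogous objects for a proper Levi subgroup $M$. Both $\LL\circ i_{\bar P}$ and $\Eis_P\circ\,\LL_M$ send $\Pi_\sigma^M$ to $\cE_\sigma$. There are natural maps
\[ \Hom(W_M,\Pi^M_\sigma)\to\Hom(W_G,\Pi_\sigma),\qquad\Hom(\cO,\cE^M_\sigma)\to\Hom(\cO,\cE_\sigma). \]
The second is the identity of $A_\sigma$. The first is multiplication by a unit of $A_\sigma$, which we absorb into an automorphism of $\cE_\sigma$. The two images of a morphism $\Pi_\sigma^M\to\Pi^M_{\sigma'}$ then induce the same map $A_\sigma\to A_{\sigma'}$. By Thm.~\ref{T:compare} they are equal. As the complexes of morphisms lie in degree $0$, this isomorphism of functors extends from the generators to $D(M)$.

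\vskip 8pt
\noindent{\bf \underline{Essential Surjectivity}}

\begin{Thm}\label{T:exhaust}
Every small complex is in the essential image of $\LL$.
\end{Thm}

\begin{proof}
Let $\cF$ be small and supported on one connected component. Let $\cE$ be the sum of the finitely many $\cE_\sigma$ on that component. The ring $E=\End\cE$ is the endomorphism ring of a progenerator of a block, so it is noetherian of finite global dimension.

The degrees of $\fib(\cF)$ are bounded independently of $\rho$. So by Prop.~\ref{P:key}, or trivially if the $\rho$ are discrete, the complex $\RHom(\cF,\cE)$ is bounded. It is therefore perfect over $E$. Hence
\[ \cF'=\RHom_E(\RHom(\cF,\cE),\cE) \]
lies in the image of $\LL$, and the evaluation map $\cF\to\cF'$ induces an isomorphism on $\RHom(-,\cE)$. Replacing $\cF$ by the cone, we may assume that $\RHom(\cF,\cE)=0$.

If $\rho$ is discrete, this says that $\fib(\cF)$, which is a representation of $\pi_0(S)$, has no invariants. If $\rho$ is not discrete, Prop.~\ref{P:key} shows that no vertex of $\Delta$ is a weight of $\fib(\cF)$. By Lemma \ref{L:list}, the complex $\cF$ vanishes at $\rho$ unless $\rho$ is special or of type (iii)(b).

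Suppose that $\rho$ is of type (b) and $\fib(\cF)\neq0$. Then $\SL_2$ acts trivially on $\fib(\cF)$. So the entries of the differential of the minimal model are $\SL_2$-invariant functions vanishing at $o$. Let $\mathfrak a\subset D$ be the ideal generated by all such functions. The top cohomology of $\cF$ has $D/\mathfrak a$ as a quotient. Since this cohomology is a sheaf on $Y$, the coordinates of $uN-N$ lie in $\mathfrak a$.

Identify $V$ with $\mathfrak{sl}_2$, with its standard elements $e$ and $h$. Consider the point
\[ u=1+ae,\qquad N=bh \]
of $\Spec D$ with values in $\C[a,b]/(a^2,b^2)$. There is no nonzero invariant linear form on $\mathfrak{sl}_2$, and the invariant bilinear forms vanish on $(e,h)$. So $\mathfrak a$ vanishes at this point. But $uN-N=ab[e,h]\neq0$, which is a contradiction.

Thus $\cF$ is supported over the special $\rho$, and there $\fib(\cF)$ is $\epsilon$-isotypic. The differential of the minimal model then has entries in $D^S=\hZ$. So each cohomology sheaf $\mathcal H$ of $\cF$ has the local form
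\[ H\otimes\C[N_1,\dots,N_m]\otimes\epsilon \]
for a finitely generated $\hZ$-module $H$. As $y_iN_i$ acts by zero, $H$ is killed by $y_1,\dots,y_m$. It follows that the evaluation map
\[ \bigoplus_\pi\Hom(\cC_\pi,\mathcal H)\otimes_{Z_\pi}\cC_\pi\longrightarrow\mathcal H \]
is an isomorphism after each completion, and hence is an isomorphism. The sum runs over the finitely many non-generic blocks meeting our component. Since $Z_\pi$ is regular and $\cC_\pi$ is flat over it, $\mathcal H$ lies in the image of $\LL$. Therefore so does $\cF$.
\end{proof}

\section{\bf Recovering the $L$-Packets}\label{S:packets}

We now prove (iv) and (v). Fix $\rho$ and work on $Y/S$. The classes of $L$-parameters $(\rho,N)$ are the $S$-orbits in $V\subset Y$. Write $\Omega_\pi$ for the orbit given by $L(\pi)$.

If $\pi$ is non-generic supercuspidal, then $\LL(P_\pi)=\cO_{Y_0}\otimes\epsilon$ and $\Omega_\pi$ is open. So (iv) is clear. Assume from now on that $\pi$ lies in the generic block.

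By Prop.~\ref{P:L}, $\pi$ is a quotient of some $i_{\bar P}\tau$, where $\tau$ is a generic essentially tempered representation of $M(F)$ with parameter $\phi=(\rho,N)=L(\pi)$. We may arrange that one of the following holds:
\begin{itemize}
\item[(A)] the exponent of $\tau$ is strictly negative for $P$, and $\pi$ is the Langlands quotient (this includes the case $P=G$);
\item[(B)] $\phi=\phi_1\oplus\phi_1$, and $\pi$ is the non-generic summand of $i_{\bar P}\tau$.
\end{itemize}
We abbreviate $S_{P^\vee}$, $V_{P^\vee}$, $Y_{P^\vee}$ to $S_P$, $V_P$, $Y_P$.

\begin{Lem}\label{L:orbit}
The set $V_P\cap\Omega_\pi$ is a single $S_P$-orbit, and it is open in $V_P$. In case (A), one has $S_\phi\subset P^\vee$. In case (B), one has $S_\phi=\GO_2$ and $S_\phi\cap P^\vee=\GSO_2$, and $\Omega_\pi$ is open in $V$.
\end{Lem}

\begin{proof}
On a tempered Weil--Deligne representation, the real exponents of $W_F$ are $\le0$ on the cokernel of $N$ and $\ge0$ on its kernel. Now $\Lie P^\vee$ is a sum of tempered representations twisted by $|\cdot|^a$ with $a\le0$. So $|\cdot|$ does not occur in the cokernel of $\operatorname{ad}N$ on it. This says that $[\Lie S_P,N]=V_P$, so that $S_PN$ is open in $V_P$. In case (B), the same argument applies to $\Lie G^\vee$.

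In case (A), the twists occurring in $\Lie G^\vee/\Lie P^\vee$ have $a>0$. So this quotient has no invariants, and $S_\phi^\circ\subset P^\vee$. The centralizer of the associated homomorphism $W_F\times\SL_2(\C)\to G^\vee$ meets every component of $S_\phi$. It commutes with the exponent of $\tau$, and so lies in $M^\vee$. Hence $S_\phi\subset P^\vee$.

In case (B), we have $\phi=\phi_1\otimes\C^2$ for a quadratic plane $\C^2$, and $P^\vee$ is the stabilizer of $\phi_1\otimes\ell$ for an isotropic line $\ell$. This gives the two groups.

In both cases $\dim V_P=\dim S_P-\dim S_\phi$. So every $S_P$-orbit in $V_P\cap\Omega_\pi$ is open in $V_P$, and there can be only one.
\end{proof}

Let $\hW_M$ be the completion of $W_M$ at the cuspidal support of $\tau$. It surjects onto $\tau$, so $P_\pi$ is a summand of the projective object $i_{\bar P}\hW_M$. By (ii), (iii) and Lemma \ref{L:local}, the complex
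\[ \mathcal G=\LL(i_{\bar P}\hW_M) \]
is the direct image of $\cO$ under $Y_P/S_P\to Y/S$. Lemma \ref{L:orbit} gives, for every $\pi$,
\begin{equation}\label{E:support}
V\cap\operatorname{supp}\LL(P_\pi)\ \subset\ V\cap\operatorname{supp}\mathcal G\ \subset\ \overline{\Omega}_\pi.
\end{equation}

Over the open orbit $S_PN$, the map $(u,N')\mapsto uN'-N'$ is a submersion. So near $\phi$, the stack $Y_P/S_P$ is an ordinary smooth stack, namely a neighborhood of the identity in $(S_\phi\cap P^\vee)/(S_\phi\cap P^\vee)$. In case (A) it maps to $Y/S$ by a closed immersion near $\phi$. In case (B) it is an \'etale double cover. Thus $\mathcal G$ is a sheaf near $\phi$. Its fiber there is the trivial character in case (A), and $1\oplus\sgn$ in case (B).

We prove (iv) by descending induction on $\dim\Omega_\pi$. Write $i_{\bar P}\hW_M$ as a sum of objects $P_{\pi'}$, and suppose that $\phi$ is in the support of $\LL(P_{\pi'})$. Then $\Omega_\pi\subset\overline\Omega_{\pi'}$, by \eqref{E:support} for $\pi'$. If the two orbits were different, the induction hypothesis would put $\Omega_{\pi'}$ in the support of $\mathcal G$, contrary to \eqref{E:support}. So $L(\pi')=\phi$.

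In case (A), either $P=G$ and $P_\pi=\hW$, or $\pi$ is alone in its packet. Either way, $\LL(P_\pi)$ agrees with $\mathcal G$ near $\phi$. In case (B), both members of the packet are quotients of $i_{\bar P}\tau$. The generic one contributes $\LL(\hW)=\cO$, whose fiber is trivial. So the fiber of $\LL(P_\pi)$ is $\sgn$. In all cases the support contains $\phi$, hence all of $\overline\Omega_\pi$. This proves (iv).

\vskip 5pt
For (v), we use the notation of Section \ref{S:discrete}. If $\pi$ is non-generic, then $\LL(\pi)=\cO_V\otimes\epsilon$ by construction.

Suppose that $\pi$ is generic. The sheaf $\cO_V$ is small, and $S_\phi$ acts trivially on it. So it comes from an object of the generic block, by Thm.~\ref{T:exhaust}. Each $\cE_t$ has the form $\cO/(N_i:i\in I)$. By Lemma \ref{L:node}, the complex $\RHom(\cE_t,\cO_V)$ vanishes unless $\cE_t=\cO$, and then it is $\C$. So $\LL^{-1}(\cO_V)$ lies in degree $0$, has length one, and is generic. It is therefore $\pi$.

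\section{\bf Characterization of the Functor $\LL$}\label{S:char}

It remains to prove (vi). Let $(\LL'_M)$ be a second family of equivalences satisfying (i)--(iv), and put $\Theta=\LL^{-1}\circ\LL'$.

By (ii), $\Theta$ fixes each component of $W_G$ up to isomorphism. By (ii) for $M_\sigma$ and by (iii), there are isomorphisms $\Theta(\Pi_\sigma)\cong\Pi_\sigma$. They are $A_\sigma$-linear by (i) for $M_\sigma$. Thus $\Theta$ acts on $\Hom(W_G,\Pi_\sigma)=A_\sigma$ by a unit. After rescaling the isomorphisms, we may assume that this unit is $1$.

For any $h:\Pi_\sigma\to\Pi_{\sigma'}$, the morphisms $h$ and $\Theta(h)$ now induce the same map $A_\sigma\to A_{\sigma'}$. They are equal by Thm.~\ref{T:compare}. So $\Theta$ is isomorphic to the identity on the generic blocks.

It follows that $\Theta$ preserves their orthogonal complement. The non-generic blocks have disjoint supports over $\cO(X)$. So by (i), $\Theta$ restricts to a $Z_\pi$-linear autoequivalence of the category of perfect complexes over each $Z_\pi$. Since $Z_\pi$ is a principal ideal domain, $\Theta$ sends $Z_\pi$ to $Z_\pi[n]$ for some $n$. Property (iv) forces $n=0$. Hence $\Theta$ is isomorphic to the identity, and the Main Theorem is proved. \qed

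\end{document}
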